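\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\usepackage[colorlinks]{hyperref}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\lv}{\mathfrak l}
\newcommand{\z}{\mathfrak z}
\newcommand{\affg}{\widehat{\mathfrak g}}
\newcommand{\W}{\mathscr W}
\newcommand{\aW}{\widehat W}
\newcommand{\D}{\mathcal D}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathbb O}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\vac}{\mathbf 1}
\newcommand{\qq}{\mathsf q}
\newcommand{\che}{^{\vee}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Specm}{Specm}

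\theoremstyle{plain}
\newtheorem*{MainTh}{Main Theorem}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\numberwithin{equation}{section}

\title{Rationality of principal W-algebras at arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every simple Lie algebra we determine the non-critical levels at which the simple principal $W$-algebra is $C_2$-cofinite, and those at which it is rational. The answer depends on two nilpotent orbits, attached to the level through the cells of an affine Weyl group. The $W$-algebra is $C_2$-cofinite exactly when the smaller orbit is distinguished, and rational exactly when, in addition, the two orbits coincide. The minimal series is the case of two regular orbits. In particular we prove a conjecture of Arakawa, Creutzig and Kawasetsu, and obtain infinitely many $C_2$-cofinite non-rational principal $W$-algebras in every type other than $A_n$ and $C_2$.
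\end{abstract}

\maketitle

\section{Introduction}

Let $\W_k(\g)$ be the simple principal $W$-algebra of a complex simple Lie algebra $\g$, at a level $k$ with $\kappa:=k+h\che\neq0$. Arakawa \cite{Ara15a,Ara15b} showed that $\W_k(\g)$ is lisse (that is, $C_2$-cofinite) and rational along the minimal series of Frenkel, Kac and Wakimoto \cite{FKW92}. If $\kappa=p/q$ in lowest terms and $q$ is prime to the lacing number $r$, this is the range $p\geq h\che$, $q\geq h$. Outside this range there are further rational examples \cite{ACK}, and also an example that is lisse but not rational \cite{AV}. In this paper we decide both properties for every $\g$ and every $k$.

Let $\kappa=p/q\in\Q_{>0}$. The integral Weyl group $\aW$ of $k\Lambda_0$ is an affine Weyl group acting on the real Cartan subalgebra. Consider the two points
\[
x=\rho,\qquad y=\kappa\rho\che .
\]
Their stabilizers are conjugate to finite parabolic subgroups of $\aW$. The longest elements of these subgroups lie in two-sided cells, which correspond under Lusztig's bijection to nilpotent orbits $\OO_x$ and $\OO_y$. These are orbits in ${}^L\g$ if $(q,r)=1$, and in $\g$ otherwise. For simply laced $\g$ they are $\OO(p)$ and $\OO(q)$, where $\OO(m)$ is the dense orbit in $\{e\in\g\mid(\ad e)^{2m}=0\}$.

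\begin{MainTh}
Let $\g$ be any simple Lie algebra and let $k\neq-h\che$.
\begin{enumerate}
\item $\W_k(\g)$ is lisse if and only if $\kappa\in\Q_{>0}$ and the one of $\OO_x,\OO_y$ that has the smaller dimension is distinguished.
\item $\W_k(\g)$ is rational if and only if it is lisse and $\OO_x=\OO_y$.
\end{enumerate}
For $(q,r)=1$ these levels are listed in Table \ref{table}. The other levels are obtained from them by the Feigin--Frenkel duality $(\g,\kappa)\leftrightarrow({}^L\g,1/r\kappa)$.
\end{MainTh}

\begin{table}[ht]
\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|p{0.41\textwidth}|p{0.39\textwidth}}
$\g$&lisse&rational, outside the minimal series\\\hline
$A_n$&$m\geq n+1$&none\\\hline
$B_n$&if $q\leq p$: $q\geq n+2$;\newline if $q>p$ and $p$ is even: $p>n$;\newline if $q>p$ and $p$ is odd: $3p>2n+1$&$p\in\{q-1,q-2\}$,\newline $n+2\leq q\leq2n-1$\\\hline
$C_n$&$n<\min(q,2p-1)\neq2n-1$&$q=2p-1$, $n<q\leq2n-3$\\\hline
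$D_n$&$m\geq2\lceil n/2\rceil$, or\newline $m$ even and $2n/3<m\leq n-2$&$|p-q|=1$, $m$ even,\newline $n\leq m\leq2n-4$\\\hline
$E_6$&$m=6,7$ or $m\geq9$&$[6,7]$, $[9,11]$\\\hline
$E_7$&$m=6,8$ or $m\geq10$&$[10,11]$, $[12,13]$, $[14,17]$\\\hline
$E_8$&$m=6$ or $m\geq9$&$[10,11]$, $[12,13]$, $[15,17]$,\newline $[18,19]$, $[20,23]$, $[24,29]$\\\hline
$F_4$&$p\geq3$, $q\geq5$, and $q=5$ if $p=4$&$\kappa=\frac35,\frac57,\frac79,\frac89,\frac6{11},\frac7{11},\frac8{11}$\\\hline
$G_2$&$p\geq2$, $q\geq4$&$\kappa=\frac25,\frac34,\frac35$
\end{tabular}
\medskip
\caption{Here $\kappa=p/q$, $(p,q)=(q,r)=1$ and $m=\min(p,q)$. In type $E$ the condition for rationality is that $p$ and $q$ lie in the same listed interval.}\label{table}
\end{table}

The minimal series is the case in which both orbits are regular. Main Theorem contains Conjecture 3 of Arakawa, Creutzig and Kawasetsu \cite{ACK}, which concerns eleven levels in types $D_4,E_6,E_7,E_8$; four of them were settled in \cite{ACK}. Some members of the classical families can also be approached through the coincidences of Creutzig and Linshaw \cite{CL22}. The non-rational lisse case $(D_4,\kappa=4/7)$ was predicted by Xie \cite{Xie} and established by Adamovi\'c and Vukorepa \cite{AV}.

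The link between non-admissible levels, cells and distinguished orbits was proposed by Shan, Yan and Zhao \cite{SYZ25,SYZ26}. Adamovi\'c, Dai and Sun \cite{ADS} recently classified, type by type, the quasi-lisse simple affine vertex algebras. Combined with Section \ref{sec:cells} below, their list gives another proof of the ``if'' part of (i). Our proof does not use it, and our conditions on $p$ for large $q$ agree with it. The non-semisimple tensor categories that Ostrik and Utiralova \cite{OU} attach to distinguished orbits suggested that rationality should fail when $\OO_x\neq\OO_y$.

\smallskip
Here is how the proof goes. After dualizing if necessary, we locate the vacuum module in the cell $\bc$ belonging to $\OO_x$. If $\bc$ is infinite, it supplies infinitely many simple modules. If $\bc$ is finite, the character is an entry of a positive matrix-valued heat kernel, and a Perron--Frobenius argument gives its asymptotics. These asymptotics rule out an embedding into the $W$-algebra of a proper Levi subalgebra, and this forces $\W_k(\g)$ to be lisse. For rationality we write the modular $S$-transformation of one-point functions as a Fourier transform, as in \cite{FKW92}. The transform of the vacuum involves derivatives of delta functions unless $\OO_x=\OO_y$. When there are none, a theorem of Wang and Yang \cite{WY}, which builds on work of McRae \cite{McR}, gives rationality.

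Two intermediate results may be useful elsewhere. We prove Conjecture 1 of \cite{Ara15b}, on the variety of Zhu's algebra, for principal $W$-algebras (Corollary \ref{Co:Zhu}). We also show that the principal reduction of the simple affine vertex algebra is zero or simple for all $\kappa\in\Q_{>0}$ (Theorem \ref{Th:simple}). Non-principal $W$-algebras are not treated here.

\smallskip
Section \ref{sec:Miura} describes associated varieties through Miura maps, and Section \ref{sec:simple} proves the simplicity of the reduction. Sections \ref{sec:cells} and \ref{sec:growth} study the character of $\W_k(\g)$ by means of cells. Section \ref{sec:Fourier} treats one-point functions. Main Theorem is proved in Section \ref{sec:proof}.

\smallskip
\noindent{\em Notation.} We write $l$ for the rank of $\g$, $W$ for its Weyl group, and $Q,P,Q\che,P\che$ for its root, weight, coroot and coweight lattices. The Cartan subalgebra $\h$ is identified with $\h^*$ by the normalized form, and $|\nu|^2=(\nu|\nu)$. A vertex operator algebra is rational if its $\Z_{\geq0}$-graded modules are completely reducible. If it is also lisse and of CFT type, all its modules are completely reducible \cite{ABD}. We put $R_V=V/C_2(V)$, $X_V=\Specm R_V$ and $\ch V(s)=\tr_Ve^{-sL_0}$, and denote Zhu's algebra by $A(V)$.

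\section{Miura maps and associated varieties}\label{sec:Miura}

Put $\nu_0=\rho-\kappa\rho\che$. Let $\pi$ be the Heisenberg vertex algebra of $(\h,\kappa(~|~))$, and $\pi_\nu$ its Fock module of highest weight $\nu-\nu_0$. The Miura map is a graded embedding of the universal $W$-algebra $\W^k(\g)$ into $\pi$ (see \cite{ACL19,Gen20}). It identifies $R_{\W^k(\g)}$ with $\C[\h]^W\subset R_\pi$. It also identifies $A(\W^k(\g))$ with $\C[\h]^W$, acting on the top of $\pi_\nu$ by evaluation at $\nu$. Let $\bM(\nu)$ and $\bL(\nu)$, $\nu\in\h/W$, be the corresponding Verma and simple modules. Their lowest weight is $(|\nu|^2-|\nu_0|^2)/2\kappa$, and $\W_k(\g)=\bL(\nu_0)$.

Let $\lv$ be a standard Levi subalgebra with center $\z$, simple ideals $\lv_i$ and Weyl group $W_\lv$. By \cite{Gen20},
\[
\W^k(\g)\subset\W^k(\lv):=\pi_\z\otimes\bigotimes\nolimits_i\W^{k_i}(\lv_i)\subset\pi,
\]
where $\pi_\z$ is the Heisenberg algebra of $\z$ and $k_i+h\che_{\lv_i}\in\{\kappa,r\kappa\}$. Let $\W_k(\lv)=\pi_\z\otimes\bigotimes_i\W_{k_i}(\lv_i)$ be the simple quotient. Part (i) of the next proposition is the analogue for $W$-algebras of the Wakimoto criterion in \cite{ADS}.

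\begin{Pro}\label{Pro:Levi}
Let $V=\W^k(\g)/I$ with $I$ a proper ideal. Let $\xi\in\h$ have centralizer $\lv$, and put $B=\W_k(\lv)$.
\begin{enumerate}
\item If $\xi\in X_V$, then the map $\W^k(\g)\to B$ factors through $V$.
\item If this map factors through $V$, there is $D\geq0$ such that, for all $s>0$ and all integers $M\geq1$,
\[
\ch V(s)\geq(1-e^{-s})^{lM}\,\ch B\big((1+D/M)s\big).
\]
\end{enumerate}
\end{Pro}

\begin{proof}
The substitution $b\mapsto b+(b|\xi)\vac$ on the Heisenberg factor is an automorphism of $B$ that does not preserve the grading. Let $\theta:\W^k(\g)\to B$ be the Miura map followed by this automorphism, and let $B'$ be the image of $\theta$. The weight zero component of $\theta(v)$ is the value at $\xi$ of the class of $v$ in $R_{\W^k(\g)}$.

We claim that $B=B'+B_{>n}$ for all $n\geq0$. This is clear for $n=0$. Assume it for $n-1$. Given $a,b\in B$, choose $a',b'\in B'$ congruent to them modulo $B_{>n-1}$. Then $a'_{(-2)}b'\equiv a_{(-2)}b$ modulo $B_{>n}$, so $C_2(B)\subset B'+B_{>n}$. Since $\h/W_\lv\to\h/W$ is \'etale at $\xi$, we also have $B=B'+C_2(B)+B_{>n}$. The claim follows.

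(i) By the claim, every nonzero homogeneous element of $B$ is the lowest component of an element of $B'$. Hence the lowest components of the elements of $\theta(I)$ span an ideal of $B$. This ideal does not contain $\vac$, because $\xi\in X_V$. As $B$ is simple, $\theta(I)=0$.

(ii) Let $U^1,\dots,U^l$ be homogeneous strong generators of $B$. Choose $v^i\in V$ such that $\theta(v^i)$ has lowest component $U^i$. Choose $D$ such that the components of $v^i$ have weight at most $D$ plus the weight of $U^i$.

The associated graded of $B$ for Li's filtration is a quotient of the polynomial ring in the variables $\partial^nU^i$. The standard monomials for a term order form a set $\mathcal B$ that is closed under taking divisors and lifts to a basis of $B$. The same monomials in the $v^i$ are linearly independent in $V$, as the lowest components of their images under $\theta$ show. A monomial of weight $n$ with $j$ factors gives an element of $V_{\leq n+Dj}$.

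Let $\mathcal B_M\subset\mathcal B$ consist of the monomials whose variables all have weight greater than $M$. For these $j\leq n/M$, so
\[
\ch V(s)\geq\sum_{m\in\mathcal B_M}e^{-(1+D/M)s\,\mathrm{wt}(m)} .
\]
Every element of $\mathcal B$ is the product of an element of $\mathcal B_M$ and a monomial in the remaining variables, of which there are at most $lM$. This gives the inequality.
\end{proof}

\begin{Co}\label{Co:Zhu}
For every nonzero quotient $V$ of $\W^k(\g)$ we have $\Specm\gr A(V)=X_V$. In particular, if $V$ is rational, then $V$ is lisse.
\end{Co}

\begin{proof}
The inclusion $\subset$ holds because $R_V$ surjects onto $\gr A(V)$. Let $\xi\in X_V$; we may assume that its centralizer $\lv$ is standard. Replacing $\pi_\z$ by its Fock modules in Proposition \ref{Pro:Levi}(i), we see that $\bL(\nu_0+t\xi)$ is a $V$-module for all $t\in\C$. So the kernel of $\C[\h]^W\to A(V)$ vanishes on the line $\nu_0+\C\xi$, and its leading terms vanish at $\xi$. Finally, $A(V)$ is finite-dimensional when $V$ is rational \cite{DLM98}.
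\end{proof}

\section{Simplicity of the quantized Drinfeld--Sokolov reduction}\label{sec:simple}

From now until the end of Section \ref{sec:Fourier} we assume $\kappa\in\Q_{>0}$. Let $V^k(\lambda)$ be the Weyl module of highest weight $\lambda$, let $V^k=V^k(0)$, and let $L_k$ be the simple quotient of $V^k$. The principal reduction functor $H$ is exact on the Kazhdan--Lusztig category \cite{Ara15a} and commutes with direct limits. We have $H(V^k)=\W^k(\g)$. In the Grothendieck group,
\begin{equation}\label{eq:Weyl}
[H(V^k(\lambda))]=\sum_{w\in W}\epsilon(w)\,[\bM(w(\lambda+\rho)-\kappa\rho\che)].
\end{equation}
For generic $k$ this comes from the resolution by Fock modules, and it holds for all $k$ because traces vary continuously with $k$; see \cite{ACL19,AF19}. The lowest weight of $H(V^k(\lambda))$ is the one given by the term $w=1$.

The following assertion is known for admissible $k$ \cite{Ara07,Dhi21}.

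\begin{Th}\label{Th:simple}
$H(L_k)$ is either zero or isomorphic to $\W_k(\g)$.
\end{Th}

\begin{proof}
Let $\D$ be the algebra of chiral differential operators at level $k$ on the adjoint group $G$. We use the following facts from \cite{AG02} and \cite[\S\S5--6]{Ara18}.
\begin{itemize}
\item $\D$ is a simple $\Z_{\geq0}$-graded vertex algebra. As a $\affg$-module it is induced from $\C[G[[t]]]$.
\item $\D$ carries a commuting action of a second copy $\affg'$ at level $-k-2h\che$, and $\D^{\g'[t]}=V^k$. Its conformal vector is the sum of the two Sugawara vectors.
\item The equivariant $W$-algebra $H(\D)$ is simple.
\end{itemize}
(For the adjoint group these algebras are the fixed points of the center in the ones for the simply connected group, so they remain simple.) On $U=\D$ or $U=H(\D)$, write the Virasoro operators as $L_n+L_n'$. Here $L_n'$ comes from $\affg'$, and $L_n$ from $V^k$ or $\W^k(\g)$ respectively. Both algebras are $\Z$-graded.

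The joint generalized eigenspaces of $(L_0,L_0')$ on $U$ are finite-dimensional. Indeed, $\D$ has an exhaustive filtration by Weyl modules $V^k(\lambda)$. For given $\lambda$ and $j$, finitely many of these have their top in degree $j$, and on those $L_0'=j-(\lambda|\lambda+2\rho)/2\kappa$. Since $\kappa>0$, the lowest $L_0$-weights of $V^k(\lambda)$ and $H(V^k(\lambda))$ tend to $+\infty$ with $\lambda$. This proves the claim, and shows that $L_0$ is bounded below. Hence $L_1$ is locally nilpotent on $U$. So is $L_1'$, because it lowers the degree in $\D$.

Suppose that $U$ has a nonzero functional in degree zero that kills the image of $L_1+L_1'$. By \cite{Li94,Roi04}, $U$ then has a nonzero invariant bilinear form, which is non-degenerate because $U$ is simple. The form pairs each joint eigenspace perfectly with itself. The adjoint of $a(n)\in\affg'$ is $-a(-n)$. Therefore
\begin{equation}\label{eq:dual}
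U/\g'[t^{-1}]U\ \text{ is the contragredient of }\ U^{\g'[t]}.
\end{equation}

For $U=\D$ the invariant integral on $\C[G]$ is such a functional, since the degree one part of $\D$ has no $G\times G$-invariants. So $\nabla:=\D/\g'[t^{-1}]\D$ is the contragredient of $V^k$. In particular $H(\nabla)$ has the same character as $\W^k(\g)$, so $H(\nabla)_0=\C$ and $H(\nabla)_1=0$. By exactness,
\[
H(\D)/\g'[t^{-1}]H(\D)=H(\nabla),\qquad H(\D)^{\g'[t]}=\W^k(\g).
\]
The projection $H(\D)\to H(\nabla)_0$ kills the image of $L_1$. It kills the images of $L_0'$ and $L_1'$ by the Sugawara formula. So \eqref{eq:dual} applies to $H(\D)$, and $H(\nabla)$ is the contragredient of $\W^k(\g)$.

Now $L_k$ is the image of a homomorphism $V^k\to\nabla$. Hence $H(L_k)$ is the image of a homomorphism from $\W^k(\g)$ to its contragredient. Such an image is zero or simple.
\end{proof}

\section{Cells and the character of $\W_k(\g)$}\label{sec:cells}

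For a root $\alpha$ write $2\kappa/|\alpha|^2=p_\alpha/q_\alpha$ in lowest terms, and put $\varphi_\alpha=\langle\,\cdot\,,\alpha\che\rangle/p_\alpha$. The $\varphi_\alpha$ form an irreducible root system. The hyperplanes $\varphi_\alpha=m$, $m\in\Z$, in $\h_\R$ are called \emph{walls}. The reflections in them generate
\[
\aW=W\ltimes\Lambda,\qquad\Lambda=\sum\nolimits_\alpha\Z p_\alpha\alpha=Q\cap\kappa Q\che .
\]
Let $n_x$ and $n_y$ be the numbers of walls through $x=\rho$ and $y=\kappa\rho\che$. We have
\[
\varphi_\alpha(x)=\hgt(\alpha\che)/p_\alpha,\qquad\varphi_\alpha(y)=\hgt(\alpha)/q_\alpha .
\]
Feigin--Frenkel duality holds at every non-critical level \cite{FF91,AFO18}. It exchanges these two functions of $\alpha$, and hence exchanges $\OO_x$ and $\OO_y$.

\begin{Lem}\label{Lem:order}
After applying the duality if necessary, we have for all $\alpha>0$ and $m\in\Z$:
\begin{equation}\label{eq:star}
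\varphi_\alpha(x)\leq m\leq\varphi_\alpha(y)\ \Longrightarrow\ \varphi_\alpha(x)=\varphi_\alpha(y).
\end{equation}
\end{Lem}

\begin{proof}
We may assume $(q,r)=1$. We must prove either \eqref{eq:star} or its mirror image, in which $x$ and $y$ are exchanged. Put $v=(\rho|\alpha)$ and $j=\hgt\alpha$. Then $\varphi_\alpha(x)=v/p$, $\varphi_\alpha(y)=j/q$ and $j/r\leq v\leq j$. So \eqref{eq:star} holds if $q\geq rp$, and its mirror image holds if $q\leq p$.

Let $p<q<rp$. In type $B_n$ we have $v\geq j-1$. So $j\geq mq$ implies $v\geq mp$, strictly if $j>mq$, and \eqref{eq:star} holds. In type $C_n$ we have $j\geq2v-1$. So $v\geq mp$ implies $j\geq mq$, strictly if $v>mp$, and the mirror image holds. In the two remaining types the values of $v$ in heights $j=1,2,\dots$ are, with multiplicity,
\begin{equation}\label{eq:values}
\begin{aligned}
G_2:\ &\tfrac13,1\mid\tfrac43\mid\tfrac53\mid2\mid3,\\
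F_4:\ &\tfrac12,\tfrac12,1,1\mid1,\tfrac32,2\mid2,2,\tfrac52\mid\tfrac52,3,3\mid3,\tfrac72,4\mid4,\tfrac92\mid5,5\mid\tfrac{11}2\mid6\mid7\mid8 .
\end{aligned}
\end{equation}
One reads off that \eqref{eq:star} holds when $p\leq v$ for all roots of height $q$, and that the mirror image holds otherwise.
\end{proof}

\emph{We assume \eqref{eq:star} until the end of Section \ref{sec:Fourier}, and write $V=\W_k(\g)$.}

\subsection{Cells}
Let $A$ be the fundamental alcove. For $b\in\bar A$ let $\aW_b$ be its stabilizer and $w_b$ the longest element of $\aW_b$. Let $C_z=\sum_wP_{w,z}(1)\,w$ be the Kazhdan--Lusztig basis of $\R\aW$, and let $c_z(f)$ be the coefficient of $C_z$ in $f$. Note that $C_{w_b}=\sum_{w\in\aW_b}w$. We need the following facts \cite{Lus87,Lus89,Lus03,LX88}.
\begin{enumerate}
\item[(C1)] The structure constants of the basis $C_z$ are non-negative. If $\ell(zz')=\ell(z)+\ell(z')$, then $zz'\leq_Lz'$ and $zz'\leq_Rz$. If $z\leq z'$ in the left, right or two-sided preorder, then $\ba(z)\geq\ba(z')$, with equality only if $z,z'$ lie in the same cell of that kind. Also $\ba(w_b)=\ell(w_b)$.
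\item[(C2)] Let $z,z'$ lie in the left cell of $w_b$. In the Hecke algebra over $\Z[v,v^{-1}]$, the structure constant $h_{z^{-1},z',w_b}$ is invariant under $v\mapsto v^{-1}$ and equals $\delta_{z,z'}v^{\ell(w_b)}$ plus terms of lower degree.
\item[(C3)] There are finitely many left cells. Within a two-sided cell, every left cell meets every right cell. Each two-sided cell contains a right cell consisting of elements $z$ with $zA$ dominant.
\item[(C4)] Two-sided cells correspond bijectively to nilpotent orbits in the Lie algebra dual to the root system $\{\varphi_\alpha\}$. The value of $\ba$ on a cell is the dimension of the Springer fiber. The cell of $w_b$ corresponds to the orbit with Springer representation $j_{\aW_b}^W(\mathrm{sgn})$. A cell is finite if and only if its orbit is distinguished.
\item[(C5)] On the left cell modules of a finite two-sided cell, the eigenvalues of $\Lambda$ are roots of unity. (By \cite[\S4]{Lus89} their central characters at $v=1$ are given by elements of the reductive centralizer of the orbit, which is then finite.)
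\end{enumerate}
If one intersection of a left and a right cell inside a two-sided cell is finite, then the two-sided cell is finite. Indeed, by (C3) and positivity in Lusztig's ring $J$, every $t_z$ from the two-sided cell occurs in a product $t_at_{z'}t_{a'}$, with $z'$ in the given intersection and $a,a'$ in a fixed finite set.

Define $u,u'\in\aW$ by $x+\varepsilon\rho\in uA$ and $y-\varepsilon\rho\in u'A$, for small $\varepsilon>0$. Put
\[
x_0=u^{-1}x,\qquad y_0=u'^{-1}y,\qquad d=u'^{-1}u .
\]
Then $x_0,y_0\in\bar A$ and $dx_0-y_0\in W\nu_0$. We abbreviate $\aW_{x_0},w_{x_0}$ to $\aW_x,w_x$, and similarly for $y$. Let $\Gamma$ be the left cell and $\bc$ the two-sided cell of $w_x$. Thus $\bc$ corresponds to $\OO_x$.

\begin{Lem}\label{Lem:d}
The element $d$ is longest in $\aW_yd\aW_x$, and $u,d\in\Gamma$. Moreover $n_x\geq n_y$, with equality if and only if $\OO_x=\OO_y$.
\end{Lem}

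\begin{proof}
The walls separating $A$ from $uA$ are those with $\alpha>0$ and $1\leq m\leq\varphi_\alpha(x)$. The walls separating $A$ from $u'A$ are those with $1\leq m<\varphi_\alpha(y)$. By \eqref{eq:star} the second set lies in the first, and the difference contains every wall through $x$ or $y$. So $\ell(u)=\ell(u')+\ell(d)$, and $d$ is longest in its double coset. Hence $u\leq_Ld\leq_Lw_x$ and $d\leq_Rw_y$.

By (C3) there is $z\in\Gamma$ with $zA$ dominant. As $z$ is longest in $z\aW_x$, every wall through $\mu=zx_0$ separates $A$ from $zA$. So $\mu\in P$ is strictly dominant, $\mu+\varepsilon\rho\in zA$, and $\mu-\rho$ is dominant. Every wall separating $A$ from $uA$ therefore separates $A$ from $zA$, which gives $z\leq_Ru$. Thus
\[
n_x=\ba(z)\geq\ba(u)\geq\ba(d)\geq\ba(w_x)=n_x ,
\]
and $u,d\in\Gamma$ by (C1). The last assertion follows from $d\leq_Rw_y$ and (C1).
\end{proof}

In particular $\dim\OO_x\leq\dim\OO_y$.

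\subsection{Characters}
Put $\sigma=u'w_y$, so that $y+\varepsilon\rho\in\sigma A$. For $w\in\aW$ let $\lambda_w$ be the weight of $\affg$ of level $k$ whose finite part satisfies $\bar\lambda_w+\rho=\sigma wx_0-y$. Its integral roots are the roots $\beta=\alpha+q_\alpha(\varphi_\alpha(y)+j)\delta$ with $j\in\Z$, and
\[
\langle\lambda_w+\widehat\rho,\beta\che\rangle=p_\alpha\big(\varphi_\alpha(\sigma wx_0)+j\big).
\]
The root $\beta$ is positive exactly when $\varphi_\alpha+j>0$ on $\sigma A$. So $\lambda_1$ is dominant, its integral Weyl group is $\aW$ as a Coxeter group, and $\lambda_w=w\circ\lambda_1$. For $z$ longest in $z\aW_x$, the theorem of Kashiwara and Tanisaki \cite{KT00} gives
\begin{equation}\label{eq:KT}
\ch L(\lambda_z)=\sum_{w\in\aW}c_z(w)\ch M(\lambda_w).
\end{equation}
The weight $\bar\lambda_z$ is anti-dominant exactly when $z$ is also longest in $\aW_yz$. In that case the ``$-$''-reduction, which is exact and sends $M(\lambda)$ to $\bM(\bar\lambda+\rho)$, sends $L(\lambda_z)$ to $\bL(\bar\lambda_z+\rho)$ \cite{Ara07}. Taking $z=d$ we obtain
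\begin{equation}\label{eq:char}
[V]=\sum_{w\in\aW}c_d(w)\,[\bM(wx_0-y_0)].
\end{equation}
The same theorem of \cite{KT00}, with $y$ replaced by $0$, gives
\begin{equation}\label{eq:affchar}
\ch L_k=\sum_{w\in\aW}c_u(w)\ch M(k\Lambda_0+wx_0-\rho).
\end{equation}

\begin{Pro}\label{Pro:reduction}
We have $V=H(L_k)$.
\end{Pro}

\begin{proof}
By Theorem \ref{Th:simple} it is enough to show that the reduction of the maximal ideal of $V^k$ has no vector of weight zero. The composition factors of this ideal are quotients of Weyl modules $V^k(\mu-\rho)$, with $\mu\in\aW x$ strictly dominant and $\mu\neq x$. So it is enough to show that $|\mu-y|>|x-y|$.

Take a minimal gallery from $uA$ to the alcove containing $\mu+\varepsilon\rho$. It crosses only walls $\varphi_\alpha=m$ with $\alpha>0$ and $m>\varphi_\alpha(x)$, and it crosses them from the side $\varphi_\alpha<m$. By \eqref{eq:star}, $y$ lies strictly on that side. The successive reflections carry $x$ to $\mu$, and each of them either fixes the point or moves it further from $y$.
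\end{proof}

The next argument is the affine form of the classical fact that annihilators of simple highest weight modules are constant on cells.

\begin{Pro}\label{Pro:finite}
If $V$ is lisse, then $\bc$ is finite.
\end{Pro}

\begin{proof}
Let $M$ be an $L_k$-module in the category $\mathcal O$, and let $f=f_i$ be an affine Chevalley generator. Twist the cokernel and the kernel of $M\to M[f^{-1}]$ by the lift of $s_i$ to an automorphism of $\affg$. The results are Arkhipov's twisting functor and its derived functor (see \cite{Ara04}). They lie in $\mathcal O$, and the difference of their characters has Weyl numerator equal to $s_i$ applied to the numerator of $M$.

Both are $L_k$-modules. To see this, let $\mathfrak N$ be the span of the modes of the maximal ideal of $V^k$. It is stable under $\ad\affg$. Real root vectors act on it locally nilpotently, by the commutator formula. So the lift of $s_i$ preserves $\mathfrak N$. Also, for $a\in\mathfrak N$ and $m\in M$ we have $f^Naf^{-n}m=0$ when $N\gg0$, so $\mathfrak N$ kills $M[f^{-1}]$.

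It follows that any translate of the numerator of $M$ by the Weyl group of $\affg$ is a combination of numerators of simple $L_k$-modules. Apply this to \eqref{eq:KT}, using $c_z(gw)=\sum_{z'}c_z(gC_{z'})c_{z'}(w)$. We find that if $L(\lambda_z)$ is an $L_k$-module for one $z\in\Gamma$, then it is one for all $z\in\Gamma$.

Since $V=H(L_k)$, \cite[Theorem 10.1 and the proof of Theorem 10.4]{Ara15b} apply. They say that, for $\bar\lambda$ anti-dominant, $\bL(\bar\lambda+\rho)$ is a $V$-module if and only if $L(\lambda)$ is an $L_k$-module. So $L(\lambda_d)$ is an $L_k$-module. Hence $\bL(zx_0-y_0)$ is a $V$-module for every $z\in\Gamma$ in the right cell of $d$.

These $z$ are longest in their double cosets. They give distinct modules, because $\Lambda=Q\cap\kappa Q\che$ implies that the $W$-orbit of $wx_0-y_0$ determines $\aW_yw\aW_x$. A lisse $V$ has finitely many simple modules. So $\Gamma$ meets the right cell of $d$ in a finite set, and $\bc$ is finite.
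\end{proof}

\section{Finite cells and the growth of characters}\label{sec:growth}

In this section $\bc$ is finite. Let $E$ be the left cell module of $\Gamma$. It is the quotient of $\R\aW C_{w_x}$ by the span of those $C_z$ with $\ba(z)>n_x$, and it has the basis $\{C_z\}_{z\in\Gamma}$. By (C5) its matrix coefficients are quasi-polynomial on the cosets of $\Lambda$. Let $E^1\subset E\otimes\C$ be the summand on which $\Lambda$ acts unipotently.

\begin{Lem}\label{Lem:periodic}
\begin{enumerate}
\item Let $b\in\bar A$ satisfy $\ell(w_b)=n_x$, and let $z\in\Gamma$ be longest in $\aW_bz$. Then $w\mapsto c_z(C_{w_b}wC_{w_x})$ factors through a finite quotient of $\aW$.
\item The matrix coefficients of $\Lambda$ on $E^1$ are polynomials of degree at most $n_x$.
\end{enumerate}
\end{Lem}

\begin{proof}
The formula $\langle f,f'\rangle=c_{w_x}(f^*f')$, where $w^*=w^{-1}$, defines a symmetric $\aW$-invariant form on $E$. The subspace $E^{\aW_b}$ has as a basis the $C_z$ with $z$ longest in $\aW_bz$. For two such elements, $h_{z^{-1},z',w_x}$ is divisible by $\sum_{w\in\aW_b}v^{2\ell(w)-n_x}$. By (C2) the quotient is the constant $\delta_{z,z'}$. Hence $\langle C_z,C_{z'}\rangle=|\aW_b|\,\delta_{z,z'}$, and so
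\begin{equation}\label{eq:form}
c_z(C_{w_b}f)=\langle C_z,f\rangle\qquad(f\in E).
\end{equation}
Taking $b=x_0$, we see that the form is positive definite on $E^{\aW_x}$.

Let $\bar E$ be the quotient of $E$ by the radical of the form. We claim that $\bar E$ is semisimple. Given a submodule $F$, let $F'$ be the submodule generated by the orthogonal complement of $F^{\aW_x}$ in $\bar E^{\aW_x}$. Then $F\perp F'$. Also $F+F'=\bar E$, because $\bar E^{\aW_x}$ generates $\bar E$. So $F\cap F'$ is orthogonal to $\bar E$ and vanishes, which proves the claim.

By Clifford's theorem $\Lambda$ acts semisimply on $\bar E$. By (C5) the image of $\aW$ in $GL(\bar E)$ is then finite. Now (i) follows from \eqref{eq:form}.

For (ii), the logarithms of the translations define an action of $S(\h)$ on $E^1$. By the above, $\h E^1$ lies in the radical. Let $f$ be the component of $C_{w_x}$ in $E^1$. If $\psi\in S(\h)$ is invariant under the linear part of $\aW_x$ and has no constant term, then $\psi f$ is a $\aW_x$-fixed vector in the radical, so $\psi f=0$. Thus $S(\h)f$ is a quotient of the coinvariant algebra of $\aW_x$, whose top degree is $n_x$. As $f$ generates $E^1$ over $\aW$, we get $S^n(\h)E^1=0$ for $n>n_x$.
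\end{proof}

\begin{Pro}\label{Pro:growth}
There are constants $C>0$ and $g$ such that $\ch V(s)\sim Ce^{g/s}$ as $s\downarrow0$.
\end{Pro}

The point is that no power of $s$ appears.

\begin{proof}
Let $\gamma_t(v)=t^{-l/2}e^{-\pi|v|^2/t}$. For $b,b'\in\h_\R$ define an endomorphism of $E$ by
\[
K_t(b,b')=\sum_{w\in\aW}\gamma_t(b-wb')\,w .
\]
It is real analytic in $b$ and $b'$. Since $\gamma_t*\gamma_{t'}=\gamma_{t+t'}$, we have
\begin{equation}\label{eq:semigroup}
K_{t+t'}(b,b'')=\int_AK_t(b,b')K_{t'}(b',b'')\,db' .
\end{equation}

\emph{Step 1: for $b,b'\in\bar A$ the entries of $K_t(b,b')$ are non-negative.} By continuity we may assume that $b,b'\in A$ and that $b'$ is rational. Consider the untwisted affine Lie algebra with real roots $\varphi_\alpha+j$. The point $b'$ determines, up to scale, a regular dominant integral weight $\eta$. The pair $(b,t)$ determines a point $X$ of the open dominant chamber such that $e^{(w\eta)(X)}$ is a positive constant times $\gamma_t(b-wb')$.

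The $(z,z')$ entry of $w$ is $c_z(wC_{z'})=\sum_ac_z(C_aC_{z'})\,c_a(w)$. By (C1) and \cite{KT00}, the series $\sum_wc_z(wC_{z'})e^{w\eta}$ is therefore the Weyl denominator times a non-negative combination of characters of simple modules. This series and the inverse of the denominator converge absolutely at $X$, and the denominator is positive there. This proves Step 1.

\emph{Step 2.} Put $U_t(b)=K_t(b,x_0)C_{w_x}$. By Poisson summation, $U_t(b)$ is a sum of terms $t^je^{-\lambda t}\phi_{j,\lambda}(b)$. Here $\lambda$ runs over a discrete subset of $\R_{\geq0}$, and $j$ over a finite subset of $\Z_{\geq0}$. Taking the leading term we get, uniformly on $\bar A$,
\[
U_t(b)=t^je^{-\lambda t}(\phi(b)+o(1))\qquad(t\to\infty).
\]
The function $\phi$ is analytic and nonzero, and its coordinates $\phi_z$ are non-negative on $\bar A$. By \eqref{eq:semigroup},
\[
e^{-\lambda}\phi(b)=\int_AK_1(b,b')\phi(b')\,db' .
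\]

We claim that $\phi_z(b)>0$ whenever $z$ is longest in $\aW_bz$. By Step 1 and analyticity, it suffices to show that the $(z,z')$ entry of $K_1(b,\cdot\,)$ is not identically zero for any $z'\in\Gamma$. This entry is the convolution of $\gamma_1$ with the tempered measure that has mass $c_z(C_{w_b}wC_{z'})$ at $w^{-1}b$. Choose $a$ with $c_z(C_aC_{z'})>0$. By (C1) we have $c_z(C_{w_b}C_aC_{z'})\geq|\aW_b|\,c_z(C_aC_{z'})>0$. So the measure is nonzero, and the claim follows.

\emph{Step 3.} Take $(z,b)=(w_x,x_0)$. The corresponding coordinate of $U_t(x_0)$ is
\[
|\aW_x|^{-1}\sum_wc_{w_x}(C_{w_x}wC_{w_x})\,\gamma_t(x_0-wx_0).
\]
Its coefficients are periodic by Lemma \ref{Lem:periodic}(i), so its Poisson expansion contains no positive power of $t$. Hence $j=0$.

Now take $(z,b)=(d,y_0)$. We obtain $\sum_wc_d(w)\gamma_t(y_0-wx_0)\sim C'e^{-\lambda t}$ with $C'>0$. Put $t=2\pi\kappa/s$ in \eqref{eq:char}, and use
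\begin{equation}\label{eq:eta}
\prod_{n\geq1}(1-e^{-ns})^{-1}\sim(s/2\pi)^{1/2}e^{\pi^2/6s}.
\end{equation}
The factors $t^{l/2}$ and $s^{l/2}$ cancel, and the assertion follows.
\end{proof}

\section{One-point functions and the Fourier transform}\label{sec:Fourier}

Let $\qq=e^{2\pi i\tau}$. For a $\W^k(\g)$-module $M$ put $Z_M(v,\tau)=\tr_Mo(v)\qq^{L_0-c/24}$, and put $Z_\nu=Z_{\pi_\nu}$. The modules $\pi_\nu$ and $\bM(\nu)$ are isomorphic for generic $\nu$, so $Z_\nu=Z_{\bM(\nu)}$ for all $\nu$. If $[M]=\sum n_\nu[\bM(\nu)]$, define the \emph{numerator} $N_M=\sum n_\nu\av\delta_\nu$, where $\av$ is the average over $W$. For a distribution $N$ write $Z_N=\langle N,Z_\nu\rangle$. Then $Z_M=Z_{N_M}$.

Call a $W$-invariant sum $N$ of derivatives of delta functions \emph{discrete} if $|\nu|^2$ is real on its support and each bound $|\nu|^2\leq R$ holds at only finitely many points of the support. In that case $Z_N(v,\tau)$ is a formal series in real powers of $\qq$ with coefficients in $\C[\tau]$.

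\begin{Lem}\label{Lem:triangular}
Let $N$ be discrete.
\begin{enumerate}
\item If $Z_N=0$, then $N=0$.
\item If $N$ involves no derivatives and $Z_N$ vanishes on an ideal $I$, then $N$ is a combination of numerators of simple $\W^k(\g)/I$-modules.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $N'$ be the part of $N$ on which $|\nu|^2$ is minimal. The constant term of the leading coefficient of $Z_N(v,\tau)$ is $\langle N',[v]\rangle$, where $[v]\in\C[\h]^W$ is the class of $v$ in Zhu's algebra. This proves (i).

For (ii), write $N=\sum m_\nu N_{\bL(\nu)}$ by triangularity, and discard the terms with $I\bL(\nu)=0$. Suppose that some terms remain. The leading coefficient gives $\sum m_\nu[v](\nu)=0$ for all $v\in I$, where the sum runs over the finitely many remaining $\nu\in\h/W$ with $|\nu|^2$ minimal. The image of $I$ in $\C[\h]^W$ is an ideal, so it vanishes at each of these $\nu$. By Zhu's theorem \cite{Zhu96} we get $I\bL(\nu)=0$, a contradiction.
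\end{proof}

For $v$ of weight $n$ in Zhu's grading $L[0]$, put $(SZ)(v,\tau)=\tau^{-n}Z(v,-1/\tau)$. For a tempered distribution $N$ on $\h_\R$, put
\[
\widehat N(\xi)=\kappa^{-l/2}\int e^{-2\pi i(\nu|\xi)/\kappa}N(\nu).
\]

\begin{Lem}\label{Lem:S}
We have $SZ_N=Z_{\widehat N}$.
\end{Lem}

\begin{proof}
We compute in $\pi$, equipped with the conformal vector of $\W^k(\g)$. For $b\in\h$, the vector $\tilde b=b_{-1}\vac+(b|\nu_0)\vac$ has $L[0]$-weight one, and $o(\tilde b)=(b|\nu)$ on $\pi_\nu$. The trace formula for free bosons \cite{DMN01}, applied to the generating series $v=\exp(\sum_{n\geq1}\tilde b_n[-n])\vac$, reads
\[
Z_\nu(v,\tau)=\eta(\tau)^{-l}\exp\Big(\frac{\pi i\tau|\nu|^2}\kappa+(b_1|\nu)+\frac\kappa2\sum_{m,n}c_{mn}(b_m|b_n)E_{m+n}(\tau)\Big).
\]
The $c_{mn}$ are constants with $c_{11}=1$. The Eisenstein series $E_j$ are modular for $j>2$, and $E_2(-1/\tau)=\tau^2E_2(\tau)-\tau/2\pi i$. In particular $Z_\nu(v,\tau)$ is a Schwartz function of $\nu$ for each $v\in\pi$. A Gaussian integration gives
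\[
SZ_\nu=\kappa^{-l/2}\int e^{-2\pi i(\nu|\xi)/\kappa}Z_\xi\,d\xi ,
\]
the anomaly of $E_2$ being the term that comes from completing the square.
\end{proof}

Suppose that $\bc$ is finite. Averaging the coefficients of \eqref{eq:char} over double cosets, we get
\begin{equation}\label{eq:NV}
N_V=\frac1{|\aW_x||\aW_y|}\sum_wc_d(C_{w_y}wC_{w_x})\av\delta_{wx_0-y_0}.
\end{equation}
The coefficients are quasi-polynomial, so $N_V$ is tempered and $\widehat N_V$ is discrete.

\begin{Pro}\label{Pro:order}
Let $\bc$ be finite.
\begin{enumerate}
\item If $n_x=n_y$, then $\widehat N_V$ involves no derivatives.
\item At each point of $\aW x-y$, the distribution $\widehat N_V$ is either zero or of order exactly $n_x-n_y$.
\end{enumerate}
\end{Pro}

\begin{proof}
(i) By Lemma \ref{Lem:periodic}(i) the coefficients in \eqref{eq:NV} are periodic. Apply Poisson summation.

(ii) Let $F=\sum_wc_u(w)\delta_{wx_0}$ be the numerator of $L_k$ from \eqref{eq:affchar}. It is $W$-anti-invariant and supported on $P$. By Proposition \ref{Pro:reduction} and \eqref{eq:Weyl}, $N_V$ is the $W$-average of the translate of $F$ by $-y$. The Weyl denominator formula gives
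\begin{equation}\label{eq:product}
\widehat N_V(\zeta)=|W|^{-1}\,\widehat F(\zeta)\prod_{\alpha>0}2i\sin\pi\langle\zeta,\alpha\che\rangle .
\end{equation}

Let $\xi=x'-y$ with $x'\in\aW x$. Near $\xi$ we have $\widehat F=\psi(\partial)\delta_\xi$ for a polynomial $\psi$. Since $u\in\Gamma$, the masses $c_u(wC_{w_x})$ of $F$ are matrix coefficients of $E$. Since $(\Lambda|\xi)\subset\kappa\Z$, only $E^1$ contributes at $\xi$. So $\deg\psi\leq n_x$ by Lemma \ref{Lem:periodic}(ii).

On the other hand, $\widehat F$ is anti-invariant under $W\ltimes\kappa Q\che$. We have $(\xi|\alpha)\in\kappa\Z$ exactly when $\varphi_\alpha(x')\in\Z$, which happens for $n_x$ positive roots. So $\psi$ is divisible by the product of these roots. Hence $\psi$ is zero or homogeneous of degree $n_x$.

Finally, $\langle\xi,\alpha\che\rangle\in\Z$ exactly when $\varphi_\alpha(y)\in\Z$. So near $\xi$ the product in \eqref{eq:product} is a nowhere vanishing function times $n_y$ linear forms that vanish at $\xi$. Multiplying $\psi(\partial)\delta_\xi$ by these forms gives zero or a homogeneous distribution of order $n_x-n_y$. Multiplying by a nowhere vanishing function does not change the order.
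\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

Let $V=\W_k(\g)$. This vertex operator algebra is simple and of CFT type. It is self-contragredient, because $V_1=0$.

\subsection{The lisse levels}
Suppose first that $\kappa\notin\Q_{\geq0}$. By \cite{KT00,Ara07}, $[V]$ is then a finite combination of classes of Verma modules. Hence $Z_V(\vac,-1/\tau)$ is asymptotic to a nonzero multiple of $\tau^{-m}\qq^{-l/24}$ as $\tau\to i\infty$, for some $m\geq l/2$. If $V$ were lisse, Miyamoto's theorem \cite{Miy04} would express this function as a finite sum of series in $\tau^j\qq^a\C[[\qq]]$ with $j\in\Z_{\geq0}$ and $a\in\Q$. So $V$ is not lisse.

Now let $\kappa\in\Q_{>0}$. By Lemma \ref{Lem:order} we may assume \eqref{eq:star}, and then $\OO_x$ is the smaller orbit. By (C4) we must show that $V$ is lisse if and only if $\bc$ is finite. One implication is Proposition \ref{Pro:finite}.

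Suppose that $\bc$ is finite and that $V$ is not lisse. By Proposition \ref{Pro:Levi}(i), the Miura map induces an embedding $V\hookrightarrow B=\W_k(\lv)$ for a proper Levi subalgebra $\lv$. Choose $\lv$ minimal. Then each factor $\W_{k_i}(\lv_i)$ is lisse, since otherwise the same proposition would give a smaller Levi subalgebra. So Propositions \ref{Pro:finite} and \ref{Pro:growth} apply to each factor, after dualizing it if necessary. Together with \eqref{eq:eta} they give
\[
\ch V(s)\sim Ce^{g/s},\qquad\ch B(s)\sim C's^{\dim\z/2}e^{g'/s},\qquad C,C'>0 .
\]
As $\ch V\leq\ch B$ and $\z\neq0$, we get $g<g'$. But Proposition \ref{Pro:Levi}(ii) gives $g\geq g'/(1+D/M)$ for every $M$. This contradiction proves (i).

\subsection{The rational levels}
By Corollary \ref{Co:Zhu} a rational $V$ is lisse. So we may assume that $\kappa\in\Q_{>0}$, that \eqref{eq:star} holds and that $\bc$ is finite. By Lemma \ref{Lem:d} we must show that $V$ is rational if and only if $n_x=n_y$. We use the following theorem.

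\begin{Th}[{\cite[Main Theorem 1.2]{WY}, building on \cite{McR}}]\label{Th:WY}
Let $V$ be a simple lisse vertex operator algebra. If $SZ_V$, as a function of both $v$ and $\tau$, is a linear combination of the functions $Z_X$ of simple $V$-modules $X$, then $V$ is rational.
\end{Th}

Let $n_x=n_y$. By Lemma \ref{Lem:S} we have $SZ_V=Z_{\widehat N_V}$, and this function vanishes on the maximal ideal of $\W^k(\g)$. By Proposition \ref{Pro:order}(i) and Lemma \ref{Lem:triangular}(ii), it is a combination of the functions $Z_X$ of simple $V$-modules. So $V$ is rational by Theorem \ref{Th:WY}.

Conversely, let $V$ be rational. By Zhu's theorem \cite{Zhu96} we have $SZ_V=\sum_XS_{VX}Z_X$, summed over the simple $V$-modules. By Huang's proof of the Verlinde formula \cite{Hua08}, every $S_{VX}$ is nonzero. Conformal weights are rational \cite{Miy04}, so each $N_X$ is discrete, and Lemma \ref{Lem:triangular}(i) gives
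\begin{equation}\label{eq:Smatrix}
\widehat N_V=\sum_XS_{VX}N_X .
\end{equation}
The set $\Omega=W(\aW x-y)$ is stable under $W$ and under the integral Weyl groups of its elements. By the linkage principle and \cite{Ara07}, each $N_X$ is therefore supported either in $\Omega$ or in its complement. The $N_X$ are linearly independent, $N_V$ is supported in $\Omega$, and $S_{VV}\neq0$. Hence $\widehat N_V$ is nonzero at some point of $\aW x-y$. By \eqref{eq:Smatrix} it has order zero there, so $n_x=n_y$ by Proposition \ref{Pro:order}(ii). This proves (ii).

Equation \eqref{eq:Smatrix} also classifies the simple modules in terms of Kazhdan--Lusztig polynomials.

\begin{Co}
Let $V=\W_k(\g)$ be rational, and expand the Fourier transform of \eqref{eq:NV} as $\widehat N_V=\sum m_\nu N_{\bL(\nu)}$. The simple $V$-modules are exactly the $\bL(\nu)$ with $m_\nu\neq0$.
\end{Co}

\subsection{The table}
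Let $(q,r)=1$. It remains to identify the orbits.

\emph{Simply laced types.} By \cite{SYZ25} we have $\OO_x=\OO(p)$ and $\OO_y=\OO(q)$, and the orbits $\OO(m)$ are tabulated there. They are regular for $m\geq h$. In type $A$ no other orbit is distinguished. In type $D_n$ the other distinguished ones are, for even $m$,
\begin{align*}
\OO(m)=\OO(m+1)&=(m+1,\,2n-m-1),&&n\leq m\leq2n-4,\\
\OO(m)&=(m+1,\,m-1,\,2n-2m-1,\,1),&&2n/3<m\leq n-2 .
\end{align*}
In type $E$ they are the following, with the values of $m$ after the colon.
\begin{itemize}
\item $E_6(a_3)$: 6, 7; \ $E_6(a_1)$: 9--11.
\item $E_7(a_5)$: 6; \ $E_7(a_4)$: 8; \ $E_7(a_3)$: 10, 11; \ $E_7(a_2)$: 12, 13; \ $E_7(a_1)$: 14--17.
\item $E_8(a_7)$: 6; \ $E_8(b_6)$: 9; \ $E_8(a_6)$: 10, 11; \ $E_8(a_5)$: 12, 13; \ $E_8(b_4)$: 14; \ $E_8(a_4)$: 15--17; \ $E_8(a_3)$: 18, 19; \ $E_8(a_2)$: 20--23; \ $E_8(a_1)$: 24--29.
\end{itemize}

\emph{Types $F_4$ and $G_2$.} We read $n_x$ and $n_y$ from \eqref{eq:values}. For $F_4$,
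\begin{align*}
n_x&=16,7,4,3,2,1,1,1&&(p=1,\dots,8),\\
n_y&=24,6,4,2,1,1&&(q=1,3,\dots,11).
\end{align*}
For $G_2$ we have $n_x=3,1,1$ for $p=1,2,3$, and $n_y=6,2,1,1$ for $q=1,2,4,5$. All other values are zero. An orbit is distinguished exactly when its Springer fiber has dimension $0,1,2$ or $4$ in type $F_4$, and $0$ or $1$ in type $G_2$.

\emph{Types $B_n$ and $C_n$.} We use (C4). The stabilizers are found by sorting the coordinates of $\pm x$ or $\pm y$ into residue classes. Each stabilizer is a product of symmetric groups and one further factor, which is of type $B_c$, $C_c$, $D_c$, or $C_a\times C_{a'}$ with $a'\in\{a,a+1\}$.

Truncated induction of the sign from this factor gives the zero orbit for $B_c$ and $C_c$, the minimal orbit for $D_c$, and the orbit $(2^{2a},1^{2a'-2a+1})$ for $C_a\times C_{a'}$. The symmetric groups contribute Lusztig--Spaltenstein induction (compare \cite{Som01}). To state the result, let $[m]_N=(m^b,v)$ be the partition of $N=bm+v$ with $0\leq v<m$.

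For $\g=C_n$, the orbits $\OO_y$ and $\OO_x$ are the orthogonal collapses of $[q]_{2n+1}$ and $[2p]_{2n+1}$. Put $m=q$ or $m=2p-1$ respectively. The orbit is regular if $m>2n$. It is $(m,2n-m,1)$ if $n<m<2n$. It has a repeated part if $m\leq n$.

For $\g=B_n$, the orbit $\OO_y$ is the symplectic collapse of $[q]_{2n}$. It is regular if $q>2n$, and it is $(q-1,2n-q+1)$ if $n+2\leq q<2n$. Otherwise it has a repeated part.

For even $p$, the orbit $\OO_x$ is $[p]_{2n}$, which has distinct parts exactly when $p>n$. For odd $p>2n$ it is regular. For odd $p<2n$, move one box of $[p]_{2n}$ from row $2\lceil b/2\rceil$ to the first row, and collapse. This gives $(p+1,2n-p-1)$ if $b=1$, and $(p+1,p-1,2n-2p)$ if $b=2$. It gives a repeated part if $b\geq3$. So the parts are distinct exactly when $3p>2n+1$.

In both types an orbit is distinguished exactly when its parts are distinct. The proof of Lemma \ref{Lem:order} shows which of the two orbits is the smaller. Comparing the partitions gives Table \ref{table}, and the proof of Main Theorem is complete.\qed

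\end{document}
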